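# The mean curvature integral under continuous bending: the critical exponent is 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_t$ be a family of immersions of a closed surface in $\mathbb R^3$, all inducing the same metric. Almgren and Rivin proved that $\int H_t\,dA$ is constant when the family is smooth. We determine how much regularity in $t$ this requires. The integral is constant whenever $t\mapsto f_t$ is Hölder continuous in $C^2$ with exponent $1/3$, and the corresponding statement holds for hypersurfaces of Einstein manifolds. The exponent is optimal even for $C^\infty$ surfaces. We construct a family of mutually isometric smooth embedded spheres, Hölder continuous with every exponent below $1/3$ in every $C^j$ norm, along which the integral changes. In particular, the mean curvature integral is not invariant under continuous bendings of smooth closed surfaces.

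## 1 Introduction

Our starting point is an elementary substitution. Given real variables $q,v$ and a large number $\omega$, put
$$X=\omega^{-1/2}e^{i\omega q},\qquad P=i\omega^{-1/2}ve^{i\omega q}.$$
Then $P\cdot dX=v\,dq$, although $X$ and $P$ are small. Like a gear, the substitution trades a large slow motion for a small fast one that transmits the same work.

Now remove a small disc from a surface that is being bent. The variation of the mean curvature integral over the remainder is a boundary term, essentially of the form $\oint v\,dq$. For a smooth bending this term disappears as the disc shrinks. We build nested annuli, each of which performs the above substitution on the motion of its outer boundary. The amplitudes decay so quickly that every surface of the family is smooth at the centre, and yet the boundary term survives. Since that term is cubic in the slope of the surface, the motion is Hölder continuous with exponents up to, but not including, $1/3$.

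Invariance under smooth bendings is due to Almgren and Rivin [4], and for polyhedra to Alexander [2]. It was extended to Einstein manifolds by Rivin and Schlenker [15] and to piecewise smooth hypersurfaces by Souam [16]. Alexandrov [3] expressed the variation as a boundary integral. The proofs for curved surfaces all differentiate in $t$, whereas the rigidity problem for closed surfaces concerns bendings that are merely continuous; see [1]. Our Main Theorem 4.4 shows that invariance holds at the exponent $1/3$ and fails below it.

The example is in particular a flexible smooth sphere. Hu [10] has announced a sphere with a bending that is smooth in $t$, which therefore preserves the integral. We know that work only from the account in [1], according to which it also involves Schrödinger operators, and we do not use it.

The phenomenon is of the kind found by Whitney [17], a function that is not constant on an arc of critical points; compare [11], [13]. The exponent recalls Onsager's [7]. Several tools are borrowed. The study of surfaces of revolution mode by mode goes back to Cohn-Vossen [6], and the norm in 3.2 is of the type used in [8]. Generating polynomial Hamiltonians from quadratic ones and one cubic is an idea of [12], and the device of computing, copying and undoing in 3.7 is Bennett's [5].

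## 2 Terminology and preliminary facts

### 2.1 Bendings and their variations

**2.1.1** For a $C^2$ immersion $f$ of a closed oriented surface in $\mathbb R^3$, let $H$ be half the sum of the principal curvatures and put $M(f)=\int H\,dA$. A *bending* is a family $f_t$, $0\le t\le1$, of immersions that is continuous in $C^2$ and induces a fixed metric. It is *$\beta$-Hölder in $C^j$* if $\|f_t-f_{t'}\|_{C^j}\le C|t-t'|^\beta$.

**2.1.2** More generally, let $f$ be a closed two-sided hypersurface in a Riemannian manifold whose Ricci tensor is a constant $\gamma$ times the metric. Let $g$ and $II$ be its fundamental forms, with the sign for which unit normal speed gives $\dot g=2II$. Put
$$F(f)=\int\operatorname{tr}II\,dA+\gamma\operatorname{Vol},$$
where $\operatorname{Vol}$ is the signed volume swept out from a reference position. In $\mathbb R^3$ we have $F=2M$. The Schläfli formula of [15] states that, for every variation,
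$$\dot F=\tfrac12\int\big\langle(\operatorname{tr}II)\,g-II,\ \dot g\big\rangle\,dA.\tag{2.1}$$
By approximation this holds for $C^2$ immersions and variations.

**2.1.3** Consider a smooth bending of a compact surface in $\mathbb R^3$ whose tangent planes are nearly horizontal along the boundary. Let $u$ be the height. On a boundary circle with parameter $\theta$, let $\psi$ be the direction angle of the horizontal projection of the tangent, and let $\chi$ be the angle from the horizontal normal of the curve to the conormal. Then $\frac d{dt}\int2H\,dA$ is the sum over the boundary circles of
$$\pm\Big(\oint u\,\dot\psi_\theta\,d\theta-\frac d{dt}\oint\chi\,ds\Big),\tag{2.2}$$
with signs given by the orientation.

Indeed, let $\Omega$ be the angular velocity of an adapted frame. Up to sign, $2H\,dA=\omega_{13}\wedge\omega_2+\omega_1\wedge\omega_{23}$, and the time derivative of this form is $-d(\Omega\cdot df)$; compare [3]. Along the boundary, $\Omega\cdot df=\dot\psi\,du+\dot\chi\,ds$. Integration by parts gives (2.2).

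### 2.2 The equation for the height

**2.2.1** From now on all functions of $\theta$ have period $\pi$, and $\langle\cdot\rangle$ denotes the mean over $\theta$. We use metrics
$$g=dr^2+G^2d\theta^2,\qquad G_r=1-\mu(r,\theta),$$
whose curvature is $K=\mu_r/G$. For $|\nabla u|<1$, the metric $g-du^2$ is flat exactly when $u$ satisfies Darboux's equation $\det_g\nabla^2u=K(1-|\nabla u|^2)$; see [9]. In that case $u$ and the developing map of $g-du^2$ together form a local isometric immersion.

**2.2.2** We measure lengths in a unit $r_*$, slopes in a unit $p_*$, heights in the unit $r_*p_*$ and $\mu$ in the unit $\delta=p_*^2$. A *profile* is a path $x\mapsto(r(x),\mu(x,\cdot))$ with $r$ nonincreasing. Along a profile, Darboux's equation reads
$$u_x=r_xs,\qquad ws_x=\mu_x(1-\delta s^2-\delta a^2)+r_xm^2/G,\qquad G_x=r_x(1-\delta\mu),\tag{2.3}$$
where
$$a=u_\theta/G,\qquad w=(1-\delta\mu)s+a_\theta,\qquad m=s_\theta-(1-\delta\mu)a.$$
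Here $w/G$ and $m/G$ are the angular and mixed entries of the Hessian of $u$ in an orthonormal frame. We always have $w>0$, and we describe Cauchy data by
$$v=u-\langle u\rangle,\qquad q=\tfrac12w^2-\mu.$$

The *model equation* is the case $\delta=0$, $G=r$. It is invariant under changes of units, and a direct calculation turns it into
$$u_x=r_x\Big(w-\frac{v_{\theta\theta}}r\Big),\qquad q_x=r_x\,\frac{m^2+wm_\theta}r,\qquad m=w_\theta-\frac{v_{\theta\theta\theta}+v_\theta}r.\tag{2.4}$$
In particular, changing $\mu$ at fixed $r$ does not change $(v,q)$ in the model.

**2.2.3** Put $\kappa=(\psi_\theta-1)/\delta$ and $\nu=(1-\delta s^2-\delta a^2)^{1/2}$. Splitting the curvature vector of a circle $r=\text{const}$ into its geodesic and normal parts gives
$$\psi_\theta=\frac{(1-\delta\mu)\nu+\delta ws/\nu}{1-\delta a^2},\qquad\text{so}\qquad\kappa=q+\tfrac12(a^2-a_\theta^2)+O(\delta).\tag{2.5}$$
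We call $(v,\kappa)$ the *boundary data* of the circle.

By the Gauss–Bonnet theorem for $g-du^2$, the mean $\langle\kappa\rangle$ is independent of $r$. If it vanishes, the shift $\theta\mapsto\theta+\pi$ acts on the development as a rotation through $\pi$. The square of that rotation is the identity, so a solution on an annulus then gives a single-valued immersion.

### 2.3 Conventions for norms and inequalities

For $f=\sum f_ne^{in\theta}$, with $n$ even, put $|f|_\sigma=\sum|f_n|e^{\sigma|n|}$. This is a Banach algebra norm. The norm of a pair is the sum of the norms. Let $\mathcal Z_\sigma$ be the closed unit ball in the space of real pairs $(v,\kappa)$ of mean zero, and let $\alpha$ be the one-form $\langle v\,d\kappa\rangle$ on this space.

Section 3 depends on a large integer $k$, through the three scales
$$N=\exp(k^2),\qquad\rho=\exp(-k^{7/3}),\qquad\varepsilon=\exp(-k^{8/3}).$$
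Each of $\rho$, $\varepsilon$, $\exp(-k^3)$ is eventually smaller than any fixed power of, respectively, $1/N$, $\rho$, $\varepsilon$. The letter $C$ denotes varying constants independent of $k$ and $\sigma$. They may depend on parameters declared fixed. All assertions are made for sufficiently large $k$.

## 3 Modifications of the metric

### 3.1 Elements

If $\mu=p(x)^2/2$, the model has the solution $s=p$, for which $v=q=0$. Writing $y=s-p$, its linearization in mode $n$ is
$$(v_n)_x=r_xy_n,\qquad(py_n)_x=n^2p_xv_n/r,\qquad q_n=py_n-n^2pv_n/r.\tag{3.1}$$
For $n=0$ we omit $v_0$, and $q_0$ is constant.

An *element* is a path $(r,p)$ of one of three kinds:

- a *crease*, on which $r$ is constant;
- a *slab*, on which $p$ is constant;
- a *wave element*, given on $[0,\pi/2]$ by $r'=-p/Z$, $p'=Zr$ for a positive $C^1$ function $Z$.

We run each element over $0\le x\le1$, using a fixed smooth reparametrization that is stationary near both ends. It has *size at most $B$* if $B$ bounds $1/r$, $1/p$ and the $C^2$ norms of $r$ and $p$, and, for a wave element, also $1/Z$ and the $C^1$ norm of $Z$.

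### 3.2 Proposition

*Let $(\bar r,p)$ be an element of size at most $B$, where $B\ge N$, and let $N^{-1/2}\le\sigma\le1$. Regard as inputs the initial value of $(v,q)$, the number $\delta$, and the differences*
$$G(0)-\bar r(0),\qquad r-\bar r,\qquad\mu-p^2/2.$$
*Measure functions of $\theta$ by $|\cdot|_\sigma$ and functions of $(x,\theta)$ by $\sum e^{\sigma|n|}\|f_n\|_{C^1}$. For complex inputs of norm at most $B^{-C}$, equation (2.3) has a solution on $[0,1]$, real for real inputs. The pair $(v,q)(x)$ is holomorphic in the inputs, vanishes when they do, and is bounded by $1$ in $|\cdot|_{\sigma-N^{-1/2}}$.*

By Cauchy's estimates, its first two derivatives with respect to the inputs are bounded by $B^C$.

**Proof.** In the norm $n^2|v_n|+(1+|n|)|y_n|$, the propagator of (3.1) from $x'$ to $x$ is bounded by $B^C(1+|n||x-x'|)$. For a crease or a slab this follows by explicit integration. For a wave element, $(Zv_n')'=-n^2Zv_n$, and the logarithmic derivative of the energy $n^2|v_n|^2+|v_n'|^2$ is at most $2|Z'|/Z$. We use only wave elements for which $\int|Z'|/Z\le C$, namely those of 3.3, and we include this requirement in the definition. The bound follows.

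Put $\lambda=N^{-1/2}/3$ and use the Banach algebra with norm
$$\|f\|=\sum_n\sup_xe^{(\sigma-\lambda-\lambda x)|n|}|f_n(x)|.$$
We seek $(v,y)$ with $v_{\theta\theta}$, $y$, $y_\theta$ in this algebra. The initial loss $\lambda$ lets us pass from $(v,q)$ to $(v,y)$, and control $G_\theta$, at the cost of a factor $B^C$.

Subtract the linear part (3.1) from (2.3). The remainder is a holomorphic function of $v_\theta,v_{\theta\theta},y,y_\theta$ and the inputs, bounded by $B^C$ on a ball of radius $B^{-C}$. When the inputs vanish, it vanishes to second order in the unknowns. It loses one derivative in $\theta$, and Duhamel's integral regains that derivative, because
$$(1+|n|)\int_0^x\big(1+|n|(x-x')\big)e^{-\lambda|n|(x-x')}dx'\le C\lambda^{-2}.$$
The integral equation is therefore a contraction on a ball of radius $B^{-C}$, and it depends holomorphically on the inputs. The last loss $\lambda$ pays for the return to $(v,q)$. ∎

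### 3.3 Proposition

*Fix $c>0$. Let $B\ge N$ and $1/B\le r\le1$. For even $n$ with $0<n\le N$, let $\Gamma_n\in SL_2(\mathbb R)$ have norm at most $B$. There is a chain of at most $C$ elements of size at most $B^C$, leading from $(r,1)$ to $(r',1)$ with $r'\ge(1-c)r$, along which (3.1) acts on each $(v_n,q_n)$ by a matrix within $1/B$ of $\Gamma_n$.*

**Proof.** Creases act as the identity, so we may change $p$ freely between elements. All the matrices below have determinant one.

**Step 1: shears.** Put $\Lambda_n=n^2(n^2-1)$. A slab from $r$ to $r-h$ acts by
$$\begin{pmatrix}1-n^2h/r&-h/p\\ \Lambda_nph/(r(r-h))&1+n^2h/(r-h)\end{pmatrix}.$$
Taking $h$ to be a high power of $1/B$, we can therefore approximate, to any fixed power of $1/B$, either of the shears
$$U_b(v,q)=(v-bq,\,q),\qquad L_b(v,q)=(v,\,q+b\Lambda_nv),\qquad B^{-C}\le b\le B^C.$$
We treat these shears as exact and replace them by slabs at the end.

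**Step 2: a wave element.** We use two facts from [14, Chapters 2, 3 and 6] about the Dirichlet eigenvalues $\lambda_j$ of $-Y''+VY=\lambda Y$ on $[0,\pi/2]$. First, $V\mapsto(\lambda_j-4j^2)_{j\ge1}$ is a real analytic isomorphism from the $L^2$ potentials of mean zero that are symmetric about the midpoint onto the set of $\ell^2$ sequences for which $\lambda_j$ increases strictly. Second, the solution with $Y(0)=0$, $Y'(0)=1$ satisfies
$$Y(\pi/2)=\frac\pi2\prod_{j\ge1}\frac{\lambda_j-\lambda}{4j^2}.\tag{3.2}$$

Fix a large $J$ and numbers $\lambda_1<\dots<\lambda_J$ in $(4J^2,4(J+1)^2)$. Introduce parameters $\xi_j$, for $1\le j\le N/2$, with $|\xi_j|\le1/N$. Put $\lambda_j=4j^2+\xi_j$ for $J<j\le N/2$, and $\lambda_j=4j^2$ for larger $j$. Since $\|\xi\|_{\ell^2}\le N^{-1/2}$, the corresponding potential is holomorphic in $\xi$ and close to a fixed one.

Let $Y_0,Y_1$ be the solutions for $\lambda=0,1$ with
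$$Y_0(0)=Y_1(0)=\epsilon_0,\qquad Y_0'(0)=1,\qquad Y_1'(0)=1-\epsilon_0.$$
Since $\lambda_1>1$, both are positive for real $\xi$ when the fixed number $\epsilon_0>0$ is small. Then
$$Z=Y_0^2,\qquad r=Y_1/Y_0,\qquad p=Y_1Y_0'-Y_0Y_1'$$
is a wave element of bounded size, with $p(0)=\epsilon_0^2$ and $\int|Z'|/Z\le C$. By (3.2), its final radius tends to $\prod(1-1/\lambda_j)$ as $\epsilon_0\to0$. We may thus assume that this radius exceeds $1-1/J$.

The function $Y_0v_n$ solves the eigenvalue equation with $\lambda=n^2$. Hence the upper right entry of the matrix of this element is (3.2) at $\lambda=n^2$, divided by $-\epsilon_0Y_0(\pi/2)$. For $n=2j$ with $j\le J$, it is bounded away from zero. For $J<j\le N/2$, it is $\xi_j$ times a factor of modulus comparable to $j^{-2}$, because $\prod_{i\ne j}(1-j^2/i^2)=\pm\frac12$.

**Step 3: the low modes.** Follow the wave element by the maps $U_{1/z_i}L_{z_i(1-\xi_i)/\Lambda_{2i}}$ for $i=1,\dots,J$. The $i$th of these replaces $v$ by
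$$\big(1-(1-\xi_i)\Lambda_n/\Lambda_{2i}\big)v-q/z_i.$$
For $n=2i$ the coefficient of $v$ is $\xi_i$. Take $z_1,\dots,z_J$ to be successively much higher fixed powers of $N$. For every $j\le N/2$, the upper right entry of the whole word in mode $2j$ then has the form
$$\xi_jb_j(\xi)+e_j(\xi),\qquad|b_j|\ge N^{-C_1},\quad|e_j|\le N^{-C_1-2}.$$
Here $b_j$ and $e_j$ are holomorphic, and $C_1$ is determined before the $z_i$ are chosen. All entries of the word are bounded by $N^C$.

Suppose $|x_j|\le N^{-C_1-2}$. The map $\xi\mapsto((x_j-e_j)/b_j)_j$ sends the polydisc of radius $1/N$ into that of radius $2/N^2$, so it is a contraction on the polydisc of radius $1/(2N)$. Its fixed point is holomorphic in $x$, is real for real $x$, and makes the upper right entries equal to the $x_j$. The other entries differ from their values at $x=0$ by at most $N^C\max|x_j|$. At $x=0$ the diagonal entries are $d_j$ and $1/d_j$, both bounded by $N^C$.

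**Step 4: arbitrary matrices.** By a change of units we can start this word at any radius, multiply its upper right entries by any $R>0$, and divide its lower left entries by $R$. This multiplies $Z$ by a constant. Take $R$ to be a high power of $B$ and $x_j=t_j/R$. We obtain, to any fixed power of $1/B$, the matrices
$$P(t_j)=\begin{pmatrix}d_j&t_j\\0&1/d_j\end{pmatrix}$$
with independently prescribed $|t_j|\le B^C$.

Consider $P(t'')L_1P(t')L_1P(t)$ in one mode. Its lower left entry is $\Lambda_n(d_j+1/d_j)+\Lambda_n^2t'$, which we prescribe by choosing $t'$. If this entry is nonzero, $t$ and $t''$ prescribe the two diagonal entries, and the determinant fixes the last entry. After moving $\Gamma_n$ by less than $1/(2B)$ within $SL_2(\mathbb R)$, we may assume that its lower left entry has modulus at least $B^{-C}$. All parameters are then bounded by $B^C$.

Only three wave elements have been used, so $r'\ge(1-c)r$ if $J$ is large. ∎

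### 3.4 Gates

A *gate* is a map of pairs $z=(v,q)$ of one of two kinds.

A *linear gate* multiplies $(v_n,q_n)$ by $\Gamma_{|n|}\in SL_2(\mathbb R)$ for $0<|n|\le N$ and fixes the other modes.

A *cubic gate* fixes $q$ and adds $16\nabla_q\langle X_1X_2X_3\rangle$ to $v$, the gradient being taken for the pairing $\langle ff'\rangle$. Here the $X_i$ are the projections of $q$ onto disjoint symmetric sets of modes with $0<|n|\le N$. We also allow $X_3$ to be a fixed real trigonometric polynomial $\varphi$ of mean zero.

### 3.5 Proposition

*Fix $c>0$ and $A_0$. Let $N^{-1/4}\le\sigma\le1$ and $1/N\le r\le1$, and let $\Gamma$ be a gate whose matrices, or whose $|\varphi|_\sigma$, are bounded by $N^{A_0}$. There is a profile from $(r,\frac12)$ to $(r',\frac12)$, with $r'\ge(1-c)r$, with $C^2$ norm at most $\varepsilon^{-C}$, and with $\int\mu\,dr$ independent of $\theta$, that has the following property.*

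*For complex $z=(v,q)$ with $|z|_\sigma\le N^{A_0}$, the model equation carries $\varepsilon z$ to $\varepsilon z'$, where $z'=(v',q')$ is holomorphic in $z$ and*
$$|z'-\Gamma z|_{\sigma-kN^{-1/2}}\le N^C(\rho+|\langle q\rangle|),\qquad|\langle q'-q\rangle|\le\rho.$$
*For a sufficiently large constant $A$, the same holds for (2.3) when the profile, $\delta$ and $G-r$ are perturbed by at most $\varepsilon^A$ in the norms of 3.2.*

**Proof. Linear gates.** Apply 3.3 with $B=\rho^{-20}$. By 3.2 the nonlinear contribution to $z'$ is at most $\varepsilon B^C$. After one further loss of $N^{-1/2}$ in $\sigma$, the modes $|n|>N$ contribute at most $B^Ce^{-\sqrt N}$. Thus the error is $O(\rho^{20}(1+|z|_\sigma))$. This remains true for matrices and data as large as $N^C/\rho$.

**A squaring step.** Put $\eta=(\varepsilon/\rho)^{1/2}$ and $h=2\eta/\rho$. Change $\mu$ at fixed radius from $\frac12$ to $\frac12\eta^2$, and then to $\frac12\eta^2+\varepsilon\varphi$. Decrease $r$ by $h$, and return $\mu$ to $\frac12$ in the same way. By (2.4), only the middle part changes the data.

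Divide the descent and the ascent into $O(k^{2/3})$ creases, on each of which $p$ changes by a factor at most $N$. On each piece take the current $p$ as the unit of slope. The piece then has size at most $N^C$. Its inputs, including the term in $\varphi$, are at most $\rho N^C$, even if the first component of $z$ is as large as $N^C/\rho$. So 3.2 applies throughout.

On the middle part, in the original units, 3.2 bounds $v$, $w-\eta$, $m$ and any fixed number of their $\theta$-derivatives by $\eta\rho N^C$. By (2.4), $q/\varepsilon$ changes by at most $hN^C$, and $v/\varepsilon$ stays below $N^C/\rho$. Insert these two bounds into the first equation of (2.4). Since $h\eta/\varepsilon=2/\rho^2$, the change of $v/\varepsilon$, modulo constants, is
$$-2\rho^{-2}\sqrt{1+2\rho Q}+O(hN^C/\rho)=Q^2-2Q/\rho+O(\rho N^C),\tag{3.3}$$
where $Q$ is the initial value of $q/\varepsilon+\varphi$. Note that $h$ is smaller than every fixed power of $\rho$.

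**Cubic gates.** We now count in units of $\varepsilon$. Let $W$ be the part of $q$ outside the chosen sets of modes. For $e\in\{\pm1\}^3$ write
$$e_1e_2e_3(e_1X_1+e_2X_2+e_3X_3+W)=S_eq+\varphi_e.$$
Here $S_e$ multiplies each mode by a sign, and $\varphi_e$ is $e_1e_2\varphi$ if $X_3=\varphi$ and zero otherwise. Summing over the signs gives
$$\sum_e\tfrac13\langle(S_eq+\varphi_e)^3\rangle=16\langle X_1X_2X_3\rangle,\qquad\sum_eS_e\varphi_e=0,\qquad\sum_e\varphi_e=0.$$

For each $e$, perform the linear gate $S_e$, the squaring step with $\varphi_e$, and $S_e$ again. By (3.3), the eight steps together add $16\nabla_q\langle X_1X_2X_3\rangle-16q/\rho$ to $v$, modulo constants. A final linear gate removes the second term.

The errors in $q$ are $O(\rho^{18})$, so they remain negligible after multiplication by $N^C/\rho$. Modes above $N$ are negligible as before. A linear gate cannot change the sign of $\langle q\rangle$, and this accounts for the error $N^C|\langle q\rangle|$. The eight slabs have equal thickness and $\sum\varphi_e=0$, so $\int\mu\,dr$ is independent of $\theta$.

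**Perturbations.** We have used $O(1)$ elements of size $\rho^{-C}$ and $O(k^{2/3})$ rescaled elements of size $N^C$. By 3.2, a perturbation is amplified by at most $\varepsilon^{-C}$ in all. ∎

### 3.6 Registers

Fix an integer $\ell\ge2$, let $N^{-1/8}\le\sigma\le1$, and put
$$d=\lceil k^4/\sigma\rceil,\qquad D=2d+1,\qquad\sigma'=\sigma/k^8,\qquad\omega=N^{6\ell+6}.$$
With $\vartheta=2\theta$, write
$$q=\langle q\rangle+q^0(\vartheta)+\sqrt2\sum_{b\ge1}\operatorname{Re}\big(e^{ibD\vartheta}q^b(\vartheta)\big),$$
where the $q^b$ are trigonometric polynomials of degree at most $d$, and $q^0$ is real with mean zero. Decompose $v$ in the same way.

The values of $(v^b,q^b)$ at the $D$ *sample points* $2\pi l/D$ form *register $b$*. We call the values of $q^b$ *positions* and those of $v^b$ *momenta*. By Parseval's identity, $\langle v\,dq\rangle$ is the average over the sample points of $\sum_b\operatorname{Re}(\bar v^b\,dq^b)$.

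We shall use $O(k^2)$ registers. Their frequencies are at most $Ck^6/\sigma\le N^{1/4}$, and their weights in $|\cdot|_{2\sigma'}$ are bounded.

An *operation* on the registers $b\ge1$ is one of the following maps, applied at every sample point:

(a) a matrix of $SL_2(\mathbb R)$ acting on one register;

(b) the time one flow of a Hamiltonian that is a constant times a product of two or three coordinates from distinct registers.

Our convention is $\dot q=\partial_v\mathcal H$, $\dot v=-\partial_q\mathcal H$. For complex sample values the products mean $\operatorname{Re}(x\bar x')$ and $\operatorname{Re}(xx'\bar x'')$. Real values stay real, and all other modes are fixed.

*Every operation is a product of a bounded number of gates.* Type (a) is a linear gate. Conjugating by it, we reduce (b) to products of positions with one convenient coefficient.

For two registers $b>b'$, the cubic gate with $\varphi=2\cos(b-b')D\vartheta$ has
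$$\langle X_1X_2\varphi\rangle=\operatorname{Re}\langle q^b\bar q^{b'}\rangle,$$
as required. Three such operations and a change of sign exchange two registers.

For registers $2,3,b$ with $b\in\{4,5,6\}$ we have
$$\langle X_1X_2X_3\rangle=2^{-1/2}\operatorname{Re}\langle q^2q^3\bar q^b e^{i(5-b)D\vartheta}\rangle,$$
where the superscripts label registers. The sample average of a trigonometric polynomial $f$ of degree less than $2D$ is $\langle f\,(1+2\cos D\vartheta)\rangle$. So we obtain a triple product by moving two factors to registers $2,3$, moving the third successively to $4,5,6$, applying the cubic gate each time, and moving everything back.

Finally, $\varphi=\sqrt2\cos D\vartheta$ couples register $0$ to register $1$ in the same way. Three such couplings move the contents of register $0$ into an empty register $1$. We count this as an operation too.

### 3.7 Proposition

*There is a sequence of $O(k^2)$ operations, with coefficients bounded by $N^C$, that acts as follows on data lying in register $0$ and having sample values in $[-1,1]$.*

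(1) *The final momenta are at most $CN^{-2\ell-3}$ and the final positions at most $CN^{-4\ell-3}$. Their derivatives with respect to the initial sample values satisfy the same bounds multiplied by $\omega$.*

(2) *The form $\langle v\,dq\rangle$ pulls back to itself.*

(3) *All intermediate values are at most $N^C$. Errors of size $O(\rho N^C)$, committed in any modes at any of the steps, have total effect $O(\rho N^C)$.*

*The constant in $O(k^2)$ depends only on $\ell$.*

**Proof.** Move the data to register $1$, and let $(v,q)$ be its value at one sample point. All other registers are now zero. Put $I=\lceil6\log_2\omega\rceil$.

**Step 1.** Copy $v$ into the position of a spare register. Since the momentum of that register is zero, nothing else changes.

**Step 2.** In the positions of fresh scratch registers, compute the real and imaginary parts of
$$\zeta_0=i\omega q/2^I,\qquad\zeta_{j+1}=2\zeta_j+\zeta_j^2\quad(0\le j<I).$$
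Each operation adds to a position a bounded multiple of another position, or of a product of two others. To form a square we first make a copy. The scratch momenta are zero, so no momentum changes. All positions are bounded, and
$$E(q):=1+\zeta_I=(1+i\omega q/2^I)^{2^I}.$$

**Step 3.** Take two fresh registers, with position $X\in\mathbb R^2=\mathbb C$ and momentum $P$. Using the copy of $v$, apply Hamiltonians linear in $X$ to set $P=iEv/\omega$. Since $X=0$, nothing else changes.

**Step 4.** Apply the Hamiltonian $P\cdot\zeta_I$. This sets $X=\zeta_I$ and gives $\zeta_I$ the momentum $-P$.

**Step 5.** Undo the operations of Step 2 in reverse order. The scratch positions return to zero. These operations are cotangent lifts of maps of the positions, so by the chain rule the momentum of register $1$ becomes
$$\tilde v=v-P\cdot E'(q)=v\Big(1-\big(1+\omega^2q^2/4^I\big)^{2^I-1}\Big).$$
This is $O(\omega^{-4})$, together with its first derivatives. The scratch momenta and their derivatives are at most $C^I\le N^C$.

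The spare register now has zero momentum, and the scratch registers have zero position. Since $\tilde v\,dq+P\cdot dX=v\,dq$, assertion (2) holds at this point.

**Step 6.** Replace $(P,X)$ by $(N^{4\ell+3}P,\,N^{-4\ell-3}X)$, and $(\tilde v,q)$ by $(\omega\tilde v,\,q/\omega)$. Every other register has one coordinate identically zero, and we shrink its other coordinate by a diagonal matrix. These operations preserve $\langle v\,dq\rangle$ and give (1).

For (3), use the maximum norm on the samples, with the momenta divided by a power of $N$ that bounds them throughout. In a unit neighbourhood of the exact trajectory, each operation of Steps 2 and 5 has Lipschitz constant at most $C$ in this norm. There are $O(\log N)$ of these operations. The others are bounded in number and have Lipschitz constants at most $N^C$. Modes outside the registers are fixed. Passing between this norm and the norms of 2.3 costs a factor $N^C$ only when an error is committed and at the end. ∎

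### 3.8 Theorem

*Fix $\ell\ge2$. For large $k$ and $N^{-1/8}\le\sigma\le1$, put $p'=N^{-2\ell}$ and $\sigma'=\sigma/k^8$, and let $\varepsilon'$ be the value of $\varepsilon$ at $k+1$. There are a radius $r'\in[1/N,1/2]$ and a smooth function $\mu(r,\theta)$ on $r'\le r\le1$ with the following properties. The constants $C_j$ depend only on $j$ and $\ell$.*

(1) *We have $\mu=\frac12$ near $r=1$ and $\mu=\frac12p'^2$ near $r=r'$. The integral $\int\mu\,dr$ is independent of $\theta$, and $\|\mu\|_{C^j}\le\varepsilon^{-C_j}$.*

(2) *Suppose $0<\delta\le\exp(-k^3)$ and $G(1)$ is a constant within $\exp(-k^3)$ of $1$. For $z\in\mathcal Z_\sigma$ there is a smooth solution $u$ of (2.3) with boundary data $\varepsilon z$ at $r=1$, depending smoothly on $z$. Both $du$ and its $z$-derivative have $C^j$ norm at most $\varepsilon^{-C_j}$.*

(3) *Write the boundary data at $r'$, in the units $r'$ and $p'$, as $\varepsilon'T(z)$. Then*
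$$T(\mathcal Z_\sigma)\subset\mathcal Z_{\sigma'},\qquad\|DT\|\le N^6/p'^3,\qquad r'p'^3\varepsilon'^2\,T^*\alpha=\varepsilon^2\big(\alpha+O(\rho N^C)\big).$$

**Proof.** Express the sequence of 3.7 as $O(k^2)$ gates and concatenate their profiles from 3.5. Choose $c$, depending only on $\ell$, so small that the radius stays above $2/N$. The radius ends below $1/2$, since every wave element shrinks it by a definite factor. Finish with a crease from $p=1$ to $p=p'$.

Mollify this profile in $x$ at scale $\varepsilon^{A'}$ and subtract $\varepsilon^{A'}x$ from $r$, where $A'$ is a large constant. Then $r$ decreases strictly and $\mu$ is a smooth function of $(r,\theta)$. The trigonometric polynomial $\int(\mu-\langle\mu\rangle)\,dr$ is now $O(\varepsilon^{A'-C})$. Cancel it by subtracting from $\mu$ its product with a bump of integral one supported in a slab. This proves (1). For large $A'$ these changes are among the perturbations allowed in 3.5. So are $\delta$ and $G-r$, which are at most $\exp(-k^3)\varepsilon^{-C}$.

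Let $z\in\mathcal Z_\sigma$. By (2.5) and the implicit function theorem, the boundary data $\varepsilon z$ determine Cauchy data with $(v,q)/\varepsilon=z+O(\varepsilon N^C)$ in $|\cdot|_{2\sigma'}$. In this norm, the part of $z$ outside register $0$ is at most $\exp(-k^4)$. The samples of register $0$ lie in $[-1,1]$.

Now apply 3.5 gate by gate. The total loss in the index of the norm is $O(k^3N^{-1/2})<\sigma'/2$, and the mean of $q/\varepsilon$ stays $O(k^2\rho)$. By 3.7(3), the solution exists throughout and follows the exact sequence of operations with error $O(\rho N^C)$. The last crease and the return from $q$ to $\kappa$ add smaller errors.

The same argument applies to complex $z$ within $N^{-C}$ of $\mathcal Z_\sigma$. By Cauchy's estimate, the error is therefore $O(\rho N^C)$ in $C^1$ as a function of $z$. The bounds in (2) follow from analyticity in $\theta$ and $z$ and from repeated differentiation of (2.3), since $w$ and $|r_x|$ are at least $\varepsilon^C$.

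In the new units, $v$ is divided by $r'p'$ and $\kappa$ by $p'^2$. We have $1/r'\le N$ and $\varepsilon/\varepsilon'\le N$, and $O(N^{1/4})$ modes are in use. Hence 3.7(1) gives
$$|T(z)|_{\sigma'}\le CN^{1/4-3+2}\le1,\qquad\|DT\|\le\omega=N^6/p'^3.$$
The mean of $\kappa$ remains zero by 2.2.3. The formula for $T^*\alpha$ follows from 3.7(2). ∎

## 4 Constancy and variation of the mean curvature integral

### 4.1 The cubic estimate

*Let $f$ be a $C^2$ immersion as in 2.1.2. As $f'\to f$ in $C^2$ through immersions inducing the same metric,*
$$F(f')-F(f)=o\big(\|f'-f\|_{C^2}^3\big).\tag{4.1}$$

**Proof.** Using the exponential map along a nearby smooth immersion, represent immersions by $C^2$ sections $z$ of a vector bundle, translated so that $f$ is $z=0$. The induced metric $g(z)$ is a smooth function of the 1-jet of $z$. Formula (2.1) reads
$$DF(z)y=\big(S(z),Dg(z)y\big),$$
where the tensor density $S(z)$ is a smooth function of the 2-jet and the pairing is integration. Let $S'$, $g'$, $g''$ denote derivatives at $0$, and put $Q(z)=\frac12g''(z,z)$.

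Suppose $g(z)=g(0)$. Then, for $0\le t\le1$,
$$g'z=-Q(z)+O(\|z\|^3),\qquad g(tz)-g(0)=-t(1-t)Q(z)+O(\|z\|^3).$$
Integration by parts in $t$ gives
$$F(z)-F(0)=-\int_0^1\big(DS(tz)z,\ g(tz)-g(0)\big)\,dt=\tfrac16\big(S'z,Q(z)\big)+O(\|z\|^4).$$

Let $z_i=c_i\xi_i$ be a sequence of such sections, with $\|\xi_i\|_{C^2}=1$ and $0<c_i\to0$. After passing to a subsequence, the $\xi_i$ converge in $C^1$. The symmetry of $D^2F(0)$ gives
$$(S'\xi_j,g'\xi_i)=(S'\xi_i,g'\xi_j)=O(c_j).$$
Since $g'\xi_i=-c_iQ(\xi_i)+O(c_i^2)$, it follows that
$$\big|(S'\xi_j,Q(\xi_j))\big|\le C\big(c_i+c_j/c_i+\|\xi_i-\xi_j\|_{C^1}\big).$$
Let $j\to\infty$ and then $i\to\infty$. The left side tends to zero. As the original sequence was arbitrary, (4.1) follows. ∎

### 4.2 A sphere and its bending

Write $N_k$ and $\varepsilon_k$ for the scales of 2.3, and let $k_0$ be large.

**4.2.1 The metric.** Choose integers $\ell_k\ge2$ for $k\ge k_0$, with $\ell_{k_0}=2$. Let them tend to infinity so slowly that 3.8 applies at each $k$, and that its constants satisfy $C_j\le k^{1/4}$ for $j\le\ell_k+1$. Start with
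$$r_{k_0}=1,\qquad p_{k_0}=p_*=\exp(-k_0^3),\qquad\sigma_{k_0}=\tfrac14.$$
With $r'_k$ and $\mu_k$ given by 3.8, define
$$r_{k+1}=r'_kr_k,\qquad p_{k+1}=N_k^{-2\ell_k}p_k,\qquad\sigma_{k+1}=\sigma_k/k^8.$$
Then $\sigma_k\ge N_k^{-1/8}$, $r_k\to0$, and
$$p_k\le\exp(-k^3)\le r_k,\qquad k^{-3}\log(1/p_k)\to\infty.\tag{4.2}$$

On $r_{k+1}\le r\le r_k$ put $\mu=p_k^2\mu_k(r/r_k,\theta)$, and let $G=r-\int_0^r\mu\,dr$. By (4.2) and 3.8(1), all derivatives of $\mu$ vanish to infinite order at the origin. So $g$ is a smooth metric on the unit disc. Also, $G(r_k)/r_k$ is a constant within $\exp(-k^3)$ of $1$. Thus 3.8 applies to the $k$th annulus with $\delta=p_k^2$, and gives a map $T_k$.

Continue the metric to $r\ge1$ with rotational symmetry. Let its curvature rise smoothly from $0$ to a constant $K_0$ in the collar $1\le r\le1+p_*$, and equal $K_0$ beyond. By the intermediate value theorem we can choose $K_0=p_*^2(1+O(p_*))$ so that $G_r^2+K_0G^2=1$ beyond the collar. The metric then closes up smoothly. The result is a sphere whose part $r\ge1+p_*$ is a round sphere with a small disc removed. We call this part the *cap*.

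**4.2.2 Bending the cap.** After scaling to curvature one, the cap is the disc $|\zeta|\le1$ with the metric
$$4\varrho^2\varpi^{-2}|d\zeta|^2,\qquad\varpi=\varrho^2+|\zeta|^2,\qquad\varrho=\tfrac12p_*(1+O(p_*)),$$
and $\theta=\arg\zeta$. Put $H=(1+\varpi^4|\Psi|^2)^{1/2}$. The form $Hg+4\varrho^2\operatorname{Re}(\Psi\,d\zeta^2)$ satisfies the Gauss equation, and its Codazzi equation is
$$\Psi_{\bar\zeta}=\frac{4\varpi\bar\zeta\,|\Psi|^2+\varpi^2\,\partial_\zeta|\Psi|^2}{2H}.$$

For a small $\tau\in\mathbb C$, set $\Psi$ equal to $\tau$ plus the Cauchy transform of the right side on $|\zeta|\le2$. This is a contraction in $C^{1,1/2}$, uniformly in $\varrho\le1$. The solution $\Psi=\tau+O(|\tau|^2)$ is smooth in the interior by ellipticity. It extends holomorphically in $(\tau,\bar\tau)$ to a bidisc independent of $\varrho$. By uniqueness, rotating the form through an angle $\theta$ replaces $\tau$ by $\tau e^{2i\theta}$.

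Bonnet's theorem gives isometric immersions of the cap with these second fundamental forms. Normalize them to agree to first order at $\zeta=0$ with the round cap, placed with its hole at the bottom. The second fundamental forms differ from the round one by $O(|\tau|\varpi^2)$, and the length element is $2\varrho|d\zeta|/\varpi$. Hence the adapted frames differ from the round ones by $O(\varrho|\tau|)$.

Return to the original scale and take $p_*$ as the unit of slope. The values of $s,a,w,m$ at the boundary point $\theta=0$ are then uniformly bounded holomorphic functions of $(\tau,\bar\tau)$. Their values at $\theta$ are found by substituting $(\tau e^{2i\theta},\bar\tau e^{-2i\theta})$, so they are bounded in $|\cdot|_1$ for small $\tau$.

For real $\tau$, the second fundamental form gives, up to $O(\tau^2+p_*)$,
$$w=1-\tau\cos2\theta,\qquad m=\tau\sin2\theta.$$
By the last identity in (2.4), and by (2.5), we get $v=\frac\tau6\cos2\theta$ and $\kappa=-\tau\cos2\theta$ to the same accuracy.

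Take $\tau=\varepsilon_{k_0}t/4$ for $0\le t\le1$. The collar is an $O(p_*)$ perturbation of a constant element, so 3.2 carries the solution across it. The boundary data at $r=1$ are $\varepsilon_{k_0}z_{k_0}(t)$, where
$$z_{k_0}(t)=t\cos2\theta\,\big(\tfrac1{24},-\tfrac14\big)+o(1)\qquad(k_0\to\infty).\tag{4.3}$$
By analyticity in $\tau$, this holds in $C^1$ with respect to $t$. The horizontal projection of the boundary of the cap turns once, so $\langle\kappa\rangle=0$. Therefore $z_{k_0}(t)\in\mathcal Z_{1/4}$.

**4.2.3 Continuing to the centre.** Put $z_{k+1}(t)=T_k(z_k(t))$. Theorem 3.8 extends the height $u_t$ over all the annuli. The pieces join smoothly, since they have the same Cauchy data and solve the same equation for $u_{rr}$. By 3.8(3) and (4.2),
$$|\dot z_k|_{\sigma_k}\le C\prod_{k_0\le i<k}N_i^6\,(p_i/p_{i+1})^3\le p_k^{-3-o(1)}\qquad(k\to\infty).$$

Fix $j$ and use Cartesian coordinates on the disc. On the $k$th annulus, 3.8(2) and (4.2) give
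$$\|du_t\|_{C^j}\le p_k^{1-o(1)},\qquad\|\partial_t\,du_t\|_{C^j}\le p_k^{-2-o(1)}.$$
The first bound shows that $u_t$ extends smoothly to the centre. Together the two bounds give
$$\|du_t-du_{t'}\|_{C^j}\le p_k^{1-3\beta-o(1)}|t-t'|^\beta.$$
For $\beta<1/3$ the coefficient is bounded in $k$.

Develop the smooth flat metric $g-du_t^2$ on a disc slightly larger than $r\le1+p_*$, so as to agree with the horizontal projection of the cap on the overlap. This yields smooth isometric immersions $f_t$ of the whole sphere. The developing map is obtained by integrating linear differential equations along rays. So $f_t$ is $\beta$-Hölder in $C^j$ for all $\beta<1/3$ and all $j$.

On the $k$th annulus, the Cartesian Christoffel symbols of $g-du_t^2$ are $O(p_k/r_k)$, so their integrals along rays are $O(p_*)$. The slopes are also uniformly small. Together with the estimate for the frames on the cap, this shows that $df_t$ approaches the differential of a round sphere uniformly as $k_0\to\infty$. For large $k_0$, every $f_t$ is therefore an embedding.

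### 4.3 The boundary term

Put
$$\Theta_k=r_kp_k^3\varepsilon_k^2,\qquad\Phi_k=\Theta_k\int_0^1\alpha(\dot z_k)\,dt.$$
On the region $r\ge r_k$ the bending is smooth in $t$, so (2.2) applies there. Its first term integrates to $2\pi\Phi_k$. As $k\to\infty$, both $\oint\chi\,ds$ and the mean curvature integral over $r\le r_k$ tend to zero. Hence
$$M(f_1)-M(f_0)=\pm\pi\lim_{k\to\infty}\Phi_k.\tag{4.4}$$

By 2.2.3, every $z\in\mathcal Z_{\sigma_k}$ gives an immersion of the $k$th annulus. Applying (2.2) to this annulus shows that the integral of $\Theta_{k+1}T_k^*\alpha-\Theta_k\alpha$ along a path in $\mathcal Z_{\sigma_k}$ depends only on the endpoints. We may thus replace the path $z_k$ by a straight segment, of length at most $2$. Then 3.8(3) gives
$$|\Phi_{k+1}-\Phi_k|\le4\Theta_kN_k^6.$$
Since $\Theta_{k+1}\le N_k^{-12}\Theta_k$, the sum of these bounds over $k>k_0$ is $o(\Theta_{k_0})$.

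For the first annulus we use instead the last formula in 3.8(3). With (4.3) it gives
$$\Phi_{k_0+1}=\Theta_{k_0}\Big(-\int_0^1\frac t{96}\,\langle\cos^22\theta\rangle\,dt+o(1)\Big)=\Theta_{k_0}\Big(-\frac1{384}+o(1)\Big).$$
For large $k_0$, the limit in (4.4) is therefore nonzero.

### 4.4 Main Theorem

(1) *If a bending of a closed oriented $C^2$ surface in $\mathbb R^3$ is $\frac13$-Hölder in $C^2$, then $\int H_t\,dA$ is constant. Under the same hypothesis, the functional $F$ of 2.1.2 is constant along bendings of closed two-sided hypersurfaces in any Einstein manifold, in particular in $\mathbb R^n$, $S^n$ and $H^n$.*

(2) *There are a $C^\infty$ metric on $S^2$ and a family of $C^\infty$ isometric embeddings $f_t\colon S^2\to\mathbb R^3$, $0\le t\le1$, that is $\beta$-Hölder in $C^j$ for every $\beta<\frac13$ and every $j$, and for which*
$$\int H_1\,dA\ne\int H_0\,dA.$$

**Proof.** Under the hypothesis of (1), estimate (4.1) gives $F(f_{t'})-F(f_t)=o(|t'-t|)$ at every $t$. So $F(f_t)$ has derivative zero everywhere and is constant. For (2), take the family of 4.2 with $k_0$ large and apply 4.3. ∎
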